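# Fair and efficient division of a mixed manna is easy; competitive division is hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that finds an exactly envy-free and exactly Pareto optimal allocation of divisible goods and chores among any number of agents with linear utilities. This was open even for chores alone. We also prove that the standard route to such an allocation, a competitive equilibrium from *equal* incomes, is CLS-complete to compute for linear chores. Hardness was previously known only for unequal incomes. So, unless CLS = FP, fair and efficient division is strictly easier than competitive division.

## 1. Introduction

There are $n\ge2$ agents and $m$ divisible items. Agent $i$ has utility $u_i(z)=\sum_j u_{ij}z_j$, where the rationals $u_{ij}$ may have any sign. An *allocation* is a matrix $x\ge0$ with $\sum_i x_{ij}=1$ for every $j$. Its row $x_i$ is the bundle of agent $i$. An allocation is

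- *envy-free* (EF) if $u_i(x_i)\ge u_i(x_k)$ for all $i,k$;
- *Pareto optimal* (PO) if no allocation makes some agent better off and no agent worse off.

In a *chores* instance, $u_{ij}=-d_{ij}<0$ for all $i,j$. A *competitive equilibrium from equal incomes* (CEEI) then consists of prices $p>0$ and an allocation $x$ such that every agent earns $\sum_jp_jx_{ij}=1$, and $x_{ij}>0$ only if $j$ maximizes $p_j/d_{ij}$.

Bogomolnaia, Moulin, Sandomirskiy and Yanovskaya [1] extended the competitive rule to mixed manna and showed that it always yields an EF and PO allocation. For goods, such an allocation is found by convex programming [7]. When chores dominate, the equilibria can form a disconnected set, and efficient computation was left open.

### Best previous results

**Exact algorithms.** Polynomial time was known for a constant number of agents or items [3, 10], for bivalued chores [11], and for chores whose disutility matrix has rank two [14]. Chaudhury, Garg, McGlaughlin and Mehta [4] gave a pivoting algorithm for general instances, with no polynomial bound. All these algorithms compute an equilibrium. Efficient computation of an EF and PO allocation of divisible chores is stated as open in [11].

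**Approximation.** An $\varepsilon$-approximate CEEI for chores can be found in time polynomial in $1/\varepsilon$ and the input size [2, 5, 6]. It is only approximately envy-free.

**Hardness.** Equilibrium computation for linear chores lies in PPAD ∩ PLS [4, 5], which equals CLS [8]. Liu, Ma, Tao, Yang and Zheng [15] and Kroer, Mehta and Nan [14] recently proved it CLS-hard. Both reductions use *unequal* earning requirements. In [14] these are $1$ and $2^k$, so cloning agents does not give a polynomial reduction to equal incomes.

### New results

**Theorem 1.** For arbitrary rational utilities $u_{ij}$, an EF and PO allocation can be computed in deterministic polynomial time.

**Theorem 2.** Computing a CEEI for chores with positive rational linear disutilities is CLS-complete. Hardness holds even if, for each chore, all agents' disutilities agree within a factor $1+2^{-n}$.

By contrast, in one-sided matching markets, finding an EF and PO allocation is PPAD-hard, as is finding an equilibrium [16].

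**Ideas for Theorem 1.** When utilities are nearly identical, two linear programs halve the envy while preserving Pareto optimality. A general instance is made nearly identical by truncating its utilities near a price vector. An EF and PO allocation of the truncated instance either solves the original instance or reveals weights that increase a potential by a factor $1+1/\mathrm{poly}(n)$. The potential is a dual form of the Nash product, as in [2, 5, 6]. In those algorithms the guaranteed progress vanishes as the error tends to zero. Here it does not.

**Ideas for Theorem 2.** As in [14, 15], we simulate squares by repeated folding. With equal incomes, the auxiliary agents contribute quadratic terms that cannot be made negligible. We cancel these terms by giving each auxiliary variable a mirror image and adding a second layer of folds.

## 2. Preliminaries for Theorem 1

Scale the utilities to integers with $|u_{ij}|\le U$. For a utility matrix $v$ and weights $\alpha\ge0$, write
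$$\operatorname{envy}_v(x)=\max_{i,k}\big(v_i(x_k)-v_i(x_i)\big),\qquad W_v(\alpha)=\sum_j\max_i\alpha_iv_{ij}=\max_x\sum_i\alpha_iv_i(x_i).$$
Strictly positive weights $\alpha$ *support* $x$ if $x_{ij}>0$ implies $\alpha_iv_{ij}\ge\alpha_kv_{kj}$ for all $k$. By LP duality, $x$ is PO if and only if it has supporting weights. Such weights can be found by an LP.

An item with $\max_iu_{ij}=0$ can be set aside and finally given to an agent who values it at $0$. This preserves EF and any supporting weights. So assume there are no such items.

**Lemma 3 (rounding).** Given a rational matrix $v$ and a rational closed interval $I$, one can compute $\delta^*>0$ of polynomial encoding length with the following property. Suppose $y$ is PO, all $v_i(y_i)$ lie in $I$, and $\operatorname{envy}_v(y)<\delta^*$. Then one can compute in polynomial time an EF and PO allocation whose utilities all lie in $I$.

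*Proof.* Minimize the envy over allocations whose support lies in that of $y$ and whose utilities lie in $I$. This is an LP of size polynomial in that of $(v,I)$, whatever the support. Its value is therefore $0$ or at least some $\delta^*=2^{-\mathrm{poly}}$. Since $y$ is feasible, the value is $0$. Any weights supporting $y$ also support the solution. ∎

Call an instance *negative* if no allocation gives every agent nonnegative utility. An LP tests this. The other instances are handled by the Nash product, following [1, 7].

**Lemma 4.** Theorem 1 holds for instances that are not negative.

*Proof.* Let $A$ be the polytope of allocations with all utilities nonnegative. Let $S$ be the set of agents who have positive utility somewhere in $A$. Solving one LP per agent and averaging gives $S$ and a point of $A$ with utilities $a_i>0$ for all $i\in S$.

A maximizer $x^*$ of $\sum_{i\in S}\log u_i(x_i)$ over $A$ satisfies $\sum_{i\in S}a_i/u_i(x^*_i)\le n$ by first-order optimality. So we may add the constraints $u_i(x_i)\ge a_i/n$. On the resulting polytope the objective is concave with Lipschitz constant $2^{\mathrm{poly}}$. The ellipsoid method [12] finds a feasible point within $\eta$ of optimal, in time polynomial in the input size and $\log(1/\eta)$.

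Next maximize total utility subject to nobody being worse off. The result $x\in A$ is PO and still $\eta$-optimal.

Suppose $e=u_i(x_k)-u_i(x_i)>0$. Giving all of $x_k$ to $i$ stays in $A$ and strictly benefits $i$, so $i\in S$. This move is not a Pareto improvement, so $k\in S$.

Let $r=e/(mU)\le1$. Then $u_i(x_k)\ge(1+r)u_i(x_i)$. Moving a fraction $r/4$ of $x_k$ to $i$ multiplies the Nash product by at least
$$\big(1+\tfrac r4(1+r)\big)\big(1-\tfrac r4\big)\ge1+\tfrac{r^2}8 .$$
Hence $r^2/16\le\eta$, so $\operatorname{envy}_u(x)\le4mU\sqrt\eta$. Choose $\eta$ small enough to apply Lemma 3 with $I=[0,mU]$. ∎

For $t\in\mathbb R^n$, let $\mathrm{LP}(t)$ be the program that maximizes $\lambda$ over allocations $y$ with $v_i(y_i)\ge t_i+\lambda$ for all $i$.

**Lemma 5.** Let $(y,\lambda)$ be optimal for $\mathrm{LP}(t)$, and suppose $t_i+\lambda<0$ for all $i$. Then $y$ is PO and $v_i(y_i)=t_i+\lambda$ for all $i$.

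*Proof.* Otherwise some allocation satisfies all the constraints at $\lambda$, strictly for some agent $h$. Move a small fraction $\theta>0$ of every other bundle to $h$. The constraint of $h$ stays strict. Each $i\ne h$ now has utility at least $(1-\theta)(t_i+\lambda)>t_i+\lambda$. This contradicts the optimality of $\lambda$. ∎

## 3. Nearly identical utilities

Fix $\gamma=1/(6n^3)$. Call $v$ *flat* if, for all $i,j$,
$$p_j:=\max_kv_{kj}\ne0\qquad\text{and}\qquad v_{ij}\ge p_j-\gamma|p_j| .$$
In this section $v$ is flat. All entries of column $j$ then have the sign of $p_j$.

For $z\in\mathbb R^m$ write $p(z)=\sum_jp_jz_j$ and $\|z\|=\sum_j|p_j||z_j|$. The norm of a matrix is the sum of the norms of its rows. Flatness gives
$$|v_i(z)-p(z)|\le\gamma\|z\|,\qquad|v_i(z)-v_k(z)|\le\gamma\|z\|.\tag{1}$$

If $\alpha$ supports an allocation in which every utility is negative, then
$$\alpha_{\max}\le(1+\gamma)\alpha_{\min}.\tag{2}$$
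Indeed, each agent $i$ holds part of an item $j$ with $p_j<0$. For every $k$ we then have $\alpha_i|p_j|\le\alpha_i|v_{ij}|\le\alpha_k|v_{kj}|\le(1+\gamma)\alpha_k|p_j|$.

**Lemma 6 (proximity).** Let $x$ and $y'$ be PO, and put $\Delta_i=v_i(y'_i)-v_i(x_i)$. Among allocations with the same utilities as $y'$, let $y$ minimize $\|y-x\|$. Then $\|y-x\|\le2n\sum_i|\Delta_i|$.

*Proof.* The allocation $y$ is PO, since it has the utilities of $y'$. For each item $j$, decompose the change from $x$ to $y$ into transfers from agents whose share decreases to agents whose share increases.

Represent a transfer of amount $a>0$ by an arc of weight $a|p_j|$. Direct it from giver to receiver if $p_j>0$, and in the opposite direction if $p_j<0$. Thus the tail loses utility and the head gains utility. The total weight is $\|y-x\|/2$, and the net inflow at $i$ is $p(y_i-x_i)$.

This multigraph is acyclic. Suppose $i_1\to\dots\to i_\ell\to i_1$ is a simple cycle. Choose positive amounts of its transfers, one after another, so that the utilities of $i_2,\dots,i_\ell$ do not change. Let $z$ be the combined change. For small $\theta>0$, both $x+\theta z$ and $y-\theta z$ are allocations, and $\|y-\theta z-x\|<\|y-x\|$. Each of the three possibilities gives a contradiction:

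- If $z$ benefits $i_1$, then $x+\theta z$ dominates $x$.
- If $z$ harms $i_1$, then $y-\theta z$ dominates $y$.
- Otherwise $y-\theta z$ contradicts the minimality of $y$.

Order the agents topologically. No arc enters a prefix, and the net inflows sum to zero. So the weight leaving any prefix is at most $\frac12\sum_i|p(y_i-x_i)|$. Every arc leaves some prefix. With (1), this gives
$$\|y-x\|\le n\sum_i|p(y_i-x_i)|\le n\sum_i|\Delta_i|+n\gamma\|y-x\|.$$
Since $n\gamma\le1/2$, the lemma follows. ∎

The next lemma uses the longest-path subsidies of fair division with money [13]. Here the subsidies are paid by moving along the Pareto frontier.

**Lemma 7 (halving the envy).** Let $x$ be PO, with $\operatorname{envy}_v(x)\le\delta$ and $v_i(x_i)<-n\delta$ for all $i$. A longest-path computation and two LPs give a PO allocation $y$ with
$$\operatorname{envy}_v(y)\le\delta/2,\qquad|v_i(y_i)-v_i(x_i)|\le n\delta\quad\text{for all }i.$$

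*Proof.* Put $e_{ik}=v_i(x_k)-v_i(x_i)\le\delta$. By (2), $x$ has supporting weights $\alpha_i\in[1-\gamma,1]$. Then
$$e_{ik}-\gamma\delta\le\alpha_ie_{ik}\le\alpha_kv_k(x_k)-\alpha_iv_i(x_i).$$
The right side telescopes around cycles. So the complete digraph on the agents with arc lengths $e_{ik}-\gamma\delta$ has no positive cycle.

Let $s_i$ be the length of a longest path starting at $i$, allowing the empty path. Then
$$0\le s_i\le n\delta,\qquad e_{ik}+s_k-s_i\le\gamma\delta .$$

Solve $\mathrm{LP}(t)$ with $t_i=v_i(x_i)+s_i$. Its value satisfies $\lambda\ge-n\delta$, as $x$ shows. It satisfies $\lambda\le0$ because $x$ is PO. Hence $t_i+\lambda<0$ for all $i$. By Lemma 5 the solution is PO, and it changes the utility of $i$ by exactly $\Delta_i=s_i+\lambda\in[-n\delta,n\delta]$.

A second LP finds the allocation $y$ with these utilities that is closest to $x$. Lemma 6 gives $\|y-x\|\le2n^3\delta$. By (1),
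$$
\begin{aligned}
v_i(y_k)-v_i(y_i)&=e_{ik}+v_i(y_k-x_k)-\Delta_i\\
&\le e_{ik}+\Delta_k-\Delta_i+\gamma\|y-x\|\\
&\le\gamma\delta+2n^3\gamma\delta\le\delta/2 .\qquad∎
\end{aligned}
$$

## 4. Proof of Theorem 1

By Lemma 4 we may assume the instance is negative. Let AM and GM denote the arithmetic and geometric means. For $\beta>0$ define the scale-invariant potential
$$\Phi(\beta)=\frac{-W_u(\beta)}{n\,\mathrm{GM}(\beta)},$$
and set
$$\rho=\frac{\gamma^2}{20n},\qquad\tau=\frac{\rho}{4n^2},\qquad I=[-1-\rho,\,-1+\rho].$$

**Initial weights.** By the minimax theorem, the minimum of $W_u$ over the simplex equals $\max_x\min_iu_i(x_i)<0$. By continuity and homogeneity, some $\beta\ge\mathbf 1$ has $W_u(\beta)\le-1$. An LP finds such a $\beta$. It satisfies $\Phi(\beta)\ge2^{-\sigma}$ for a computable, polynomially bounded integer $\sigma$.

**The algorithm** repeats the following phase.

1. Scale $\beta$ so that $W_u(\beta)=-n$. Define the flat matrix
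$$v_{ij}=\max\{\beta_iu_{ij},\ p_j-\gamma|p_j|\},\qquad\text{where }p_j=\max_k\beta_ku_{kj}.$$
2. Solve $\mathrm{LP}(0)$ for $v$. Let $x$ be the solution and $-c$ the value. If $c>1+\tau$, set $y=x$ and go to step 4.
3. Starting from $x$, apply Lemma 7 with $\delta=n\tau,\ n\tau/2,\ n\tau/4,\dots$ until Lemma 3 applies. Obtain an allocation $y$ that is EF and PO for $v$, with all utilities in $I$. If $v_{ij}=\beta_iu_{ij}$ whenever $y_{ij}>0$, **output $y$** and stop.
4. Find weights $\alpha$ supporting $y$ for $v$. Replace $\beta$ by $\alpha\beta=(\alpha_i\beta_i)_i$, rounded as described below.

### The phase is well defined

We have $\sum_iv_i(x_i)\le\sum_jp_j=-n$, so $c\ge1$. By Lemma 5, $x$ is PO for $v$ and every $v_i(x_i)$ equals $-c$.

Suppose $c\le1+\tau$. Every agent $l$ has $p(x_l)\ge v_l(x_l)=-c$. Therefore
$$v_i(x_k)\le p(x_k)=-n-\sum_{l\ne k}p(x_l)\le-n+(n-1)c .$$
This gives $\operatorname{envy}_v(x)\le n(c-1)\le n\tau$.

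During the halving steps, each utility stays within $\tau+2n^2\tau\le\rho$ of $-1$. In particular it stays in $I$ and below $-n\delta$. So the hypotheses of Lemma 7 hold throughout, and Lemma 3 applies once $\delta<\delta^*$.

### The output is correct

We have $v_{ij}\ge\beta_iu_{ij}$ everywhere, with equality on the support of the output $y$. Hence
$$\beta_iu_i(y_i)=v_i(y_i)\ge v_i(y_k)\ge\beta_iu_i(y_k),$$
so $y$ is EF for $u$. For the same reason, if $\alpha$ supports $y$ for $v$, then $\alpha\beta$ supports $y$ for $u$. So $y$ is PO for $u$.

### A phase that does not stop makes progress

**Lemma 8.** In step 4, $\Phi(\alpha\beta)\ge(1+\tau)\Phi(\beta)$.

*Proof.* We have $W_u(\alpha\beta)\le W_v(\alpha)=\sum_i\alpha_iv_i(y_i)$ and $W_u(\beta)=-n$. Thus
$$\frac{\Phi(\alpha\beta)}{\Phi(\beta)}\ge\min_i\big(-v_i(y_i)\big)\cdot\frac{\mathrm{AM}(\alpha)}{\mathrm{GM}(\alpha)}.\tag{3}$$
If we came from step 2, the first factor is $c>1+\tau$, and we are done.

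Otherwise the first factor is at least $1-\rho$, and some $y_{ij}>0$ has $v_{ij}=p_j-\gamma|p_j|$. Choose $h$ with $v_{hj}=p_j$. Since $\alpha$ supports $y$,
$$\alpha_i(p_j-\gamma|p_j|)\ge\alpha_hp_j .$$
For either sign of $p_j$, this forces $\alpha_{\max}\ge(1+\gamma)\alpha_{\min}$.

Replace the two extreme weights by their geometric mean and apply the AM–GM inequality. This gives $\mathrm{AM}(\alpha)-\mathrm{GM}(\alpha)\ge(\sqrt{\alpha_{\max}}-\sqrt{\alpha_{\min}})^2/n$. Using $\mathrm{GM}(\alpha)\le\alpha_{\max}$ and $\gamma\le1/48$,
$$\frac{\mathrm{AM}(\alpha)}{\mathrm{GM}(\alpha)}\ge1+\frac{\big(1-(1+\gamma)^{-1/2}\big)^2}{n}\ge1+\frac{\gamma^2}{5n}=1+4\rho .$$
So the right side of (3) is at least $(1-\rho)(1+4\rho)\ge1+\tau$. ∎

### Running time

Giving all items to an agent of least weight shows that $-W_u(\beta)\le mU\beta_{\min}$. Hence
$$\Phi(\beta)\le mU(\beta_{\min}/\beta_{\max})^{1/n}\le mU.\tag{4}$$

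To round the new weights, first scale them so that $\beta_{\min}=1$. Inductively $\Phi(\beta)\ge2^{-\sigma}$. So $-W_u(\beta)\ge2^{-\sigma}$, and (4) gives $\beta_{\max}\le(2^\sigma mU)^n$.

Round each coordinate down to a multiple of $2^{-b}$, where $b$ is the least integer with $mU2^{-b}\le2^{-\sigma}\tau/4$. The geometric mean does not increase, and $W_u$ changes by at most $mU2^{-b}$. So rounding retains a fraction at least $1-\tau/4$ of $\Phi$.

Every phase therefore starts with weights of polynomial encoding length. Every phase but the last multiplies $\Phi$ by at least $1+\tau/2$. By (4), there are $O\big((\sigma+\log(mU))/\tau\big)$ phases, and $1/\tau=O(n^9)$.

Within a phase, $\log(1/\delta^*)$ is polynomial, and hence so is the number of halving steps. The constraint matrices of the two LPs in Lemma 7 depend only on $v$. Their right-hand sides are integer combinations of the numbers $x_{kj}$, $v_{ij}x_{kj}$, $\gamma\delta$ and $\lambda$. Taking basic solutions, Cramer's rule shows that each step multiplies a common denominator by at most $2^{\mathrm{poly}}$, where the polynomial does not depend on the step. Encoding lengths thus grow additively and remain polynomial. This proves Theorem 1. ∎

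**Remark.** The proof works for any rational $0<\gamma\le1/(6n^3)$, with running time also polynomial in $1/\gamma$. In a negative instance, let $\alpha$ support the output $y$ for $v$. Then $y$ is an exact competitive allocation at prices $\max_i\alpha_i\beta_iu_{ij}$, with budgets $\alpha_iv_i(y_i)$. By (2) and the choice of $I$, these budgets agree within a factor $1+2\gamma$. So we obtain exact EF, exact PO and nearly equal incomes simultaneously.

## 5. Proof of Theorem 2

Membership in CLS is known [4, 5, 8], so we prove hardness. The notation of this section is independent of Sections 2–4.

Fearnley, Goldberg, Hollender and Savani [9] proved that it is CLS-hard to find an $\varepsilon$-KKT point of a quadratic function on a box, with $\varepsilon$ given in binary. This is a point at which no feasible coordinate direction has derivative above $\varepsilon$. We use the following form.

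> **Box-QP.** The input is $\varepsilon>0$ and $q(y)=y^\top Qy+w^\top y$, where $Q$ is symmetric and $|Q_{ij}|\le1$. Find $y\in[-1,1]^N$ such that $\langle\nabla q(y),y^*-y\rangle\le\varepsilon$ for all $y^*\in[-1,1]^N$.

This form is also CLS-hard. The normalizations follow by rescaling. In a solution, any coordinate with $|\partial_iq(y)|>\sqrt\varepsilon$ is within $\sqrt\varepsilon$ of the bound toward which the derivative points. Moving all such coordinates to those bounds gives a $(2N+1)\sqrt\varepsilon$-KKT point.

### 5.1 Network programs and markets

A *network program* has a node set $V$, integer *masses* $B_v\ge1$, rational bounds $T_{ab}>0$ for $a\ne b$, and a rational vector $g$ with $\sum_vg_v=0$. It defines
$$P=\{X\in\mathbb R^V:X_b-X_a\le T_{ab}\text{ for all }a\neq b\},\qquad f(X)=\|X\|_B^2+2\langle g,X\rangle+\text{const},$$
where $\|X\|_B^2=\sum_vB_vX_v^2$.

A point $X\in P$ is *$\eta$-stationary* if $\langle\nabla f(X),X'-X\rangle\le\eta$ for all $X'\in P$. Equivalently,
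$$f(X')\le f(X)+\|X'-X\|_B^2+\eta\qquad\text{for all }X'\in P.\tag{5}$$

The next lemma is essentially the market encoding of [14], with an earning requirement $B_v$ replaced by $B_v$ identical agents.

**Lemma 9.** Given a network program and $\eta>0$, one can build a chores instance with $n=\sum_vB_v$ agents such that every CEEI yields an $\eta$-stationary point. Construction and decoding take time polynomial in $n$, the size of the program, and $\log(1/\eta)$.

*Proof.* Let $T=\max T_{ab}$ and $T_{aa}=0$, and let $\zeta>0$ be small. In this proof, $O(\cdot)$ hides computable factors of size $2^{\mathrm{poly}}$ that do not depend on $\zeta$.

Create one chore for each node $b$, and $B_a$ agents of type $a$ for each node $a$. Put $D_b=B_b+\zeta g_b>0$. Type $a$ has disutility $D_b(1+\zeta T_{ab})$ for chore $b$.

Take any CEEI. Put $z_b=p_b/D_b$, and let $\varphi_{ab}$ be the total money that type $a$ earns from chore $b$. Then
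$$\varphi_{ab}>0\ \Longrightarrow\ \frac{z_b}{1+\zeta T_{ab}}\ge\frac{z_{b'}}{1+\zeta T_{ab'}}\quad\text{for all }b'.\tag{6}$$
Every chore is done by someone, so $\max z\le(1+\zeta T)\min z$. Also $\sum_bD_bz_b=n=\sum_bD_b$. Hence $z_b=1+\zeta\xi_b$ with $|\xi_b|\le T$.

View the numbers $\varphi_{ab}$ with $a\ne b$ as a flow on $V$. Its net inflow at $b$ is
$$p_b-B_b=\zeta(B_b\xi_b+g_b)+O(\zeta^2).\tag{7}$$
By (6) with $b'=a$, each arc carrying flow has $z_b\ge(1+\zeta T_{ab})z_a>z_a$. So the flow is acyclic, and by (7) each arc carries $O(\zeta)$. For small $\zeta$ it follows that $\varphi_{aa}>0$ for every $a$.

Now (6) gives $z_b\le(1+\zeta T_{ab})z_a$ for all $a,b$. That is,
$$\xi_b-\xi_a\le T_{ab}z_a,\qquad\text{with equality if }\varphi_{ab}>0 .$$
Consequently, for every $X'\in P$,
$$\sum_b(p_b-B_b)(X'_b-\xi_b)=\sum_{a\ne b}\varphi_{ab}\big[(X'_b-X'_a)-(\xi_b-\xi_a)\big]\le\sum_{a\ne b}\varphi_{ab}T_{ab}(1-z_a)=O(\zeta^2).\tag{8}$$

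Let $X$ be $\xi/(1+\zeta T)$, translated so that $\sum_vB_vX_v=0$. Then $X\in P$. Summing (7) gives $\sum_bB_b\xi_b=O(\zeta)$, so $X=\xi+O(\zeta)$.

The coordinates of $\nabla f(X)$ sum to zero. When testing stationarity we may therefore translate $X'$ so that $\|X'\|_\infty\le T$. Then (7) and (8) give $\langle\nabla f(X),X'-X\rangle\le O(\zeta)$. Choose $\zeta$ accordingly. ∎

Taking also $\zeta\le2^{-n}/T$ gives the second statement of Theorem 2. It remains to reduce Box-QP to network programs with **polynomially bounded masses**.

### 5.2 Ladders

The following gadget is a version of the folding constructions in [14, 15]. The one in [14] builds on the counting network of [17].

Fix an integer $L\ge1$ and put $r_k=2^{1-k}$. A *ladder* on two existing nodes, with values $s_0,t_0$, adds $2L$ nodes with values $s_k,t_k$ for $1\le k\le L$. They satisfy
$$s_k\ge\max(s_{k-1},t_{k-1})-r_k,\qquad t_k\le\min(s_{k-1},t_{k-1})+r_k,\qquad s_k-t_k\le2r_k .$$
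These are difference constraints with positive bounds.

Let $\sigma_k,\sigma_k'\ge0$ be the slacks of the first two inequalities. Put $h_k=(s_k-t_k)/2$ and $\mu_k=(s_k+t_k)/2$. Then
$$h_k+r_k=|h_{k-1}|+\tfrac12(\sigma_k+\sigma_k'),\qquad\mu_k=\mu_{k-1}+\tfrac12(\sigma_k-\sigma_k').\tag{9}$$
In particular $|h_k|\le r_k$ for $k\ge1$.

Define $e_k=(h_k+r_k)^2-h_{k-1}^2$, and call $E=\sum_{k=1}^Le_k$ the *defect* of the ladder. By (9), $e_k\ge(\sigma_k+\sigma'_k)^2/4$. The Cauchy–Schwarz inequality gives
$$\sum_k(\sigma_k+\sigma_k')\le2\sqrt{LE},\qquad|\mu_k-\mu_0|\le\sqrt{LE}.\tag{10}$$

For $0\le k\le L$, define the translation-invariant *affine* function
$$\Lambda_k=\sum_{l=k+1}^L(2r_lh_l+r_l^2).$$
Since $2r_lh_l+r_l^2=e_l+h_{l-1}^2-h_l^2$, the sum telescopes:
$$\Lambda_k=h_k^2-h_L^2+\sum_{l>k}e_l.\tag{11}$$

Call the ladder *tight* if all $\sigma_k$ and $\sigma'_k$ vanish. Then $E=0$. If $|s_0-t_0|\le4$, induction using (9) shows that the tight values satisfy all the constraints and lie within distance $1$ of $\mu_0$.

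### 5.3 The construction

The network has three tiers.

- **Tier 0** has nodes $\pm1,\dots,\pm N$, each of mass $B$. Their values $x_a$ satisfy $x_a-x_b\le2$ for all $a,b$. Call this polyhedron $P_0$.
- **Tier 1** has a ladder on each unordered pair $\{a,b\}$ of distinct tier-0 nodes. Its nodes have mass $M$. The *mirror* of node $s_k$ of ladder $\{a,b\}$ is node $t_k$ of ladder $\{-a,-b\}$. This partitions tier 1 into mirror pairs.
- **Tier 2** has a ladder on each mirror pair. Its nodes have mass $1$.

In addition, all differences of node values are at most $6$. Where a difference has several bounds, we keep the smallest.

Let $\nu=O(N^2L^2)$ be the number of nodes, and note that $\nu\ge L$. Set
$$M=16L\nu,\qquad\kappa=64N\nu^2M\ge M^2,\qquad B=2N\kappa .$$
All masses are polynomial in $N$ and $L$.

On tier 0 use the coordinates
$$y_i=\tfrac12(x_i-x_{-i}),\qquad c_i=\tfrac12(x_i+x_{-i}).$$
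Let $\bar c$ be the mean of the $c_i$, and let $|\cdot|$ denote the Euclidean norm. Every point of $P_0$ has $y\in[-1,1]^N$. Conversely, every point with $c=0$ and $y\in[-1,1]^N$ lies in $P_0$.

Define the symmetric matrix $G$ by
$$x^\top Gx=y^\top Qy-|c-\bar c\mathbf 1|^2 .$$
Then $|G_{ab}|\le1/2$ and $G\mathbf 1=0$. The latter implies $x^\top Gx=-\sum_{\{a,b\}}G_{ab}(x_a-x_b)^2$.

Put $K_{ab}=4\kappa(1+G_{ab})\in[2\kappa,6\kappa]$. The objective is
$$f(X)=\|X\|_B^2+\kappa\,w^\top y-\sum_{\text{tier 1}}K_{ab}\Lambda_0-\sum_{\text{tier 2}}\Big(2M\Lambda_0+2\sum_{k=1}^L\Lambda_k\Big).$$
The two outer sums run over ladders, and each $\Lambda_k$ refers to the ladder being summed. The affine part is translation-invariant, so this is a network program.

Define
$$H(x)=q(y)-|c-\bar c\mathbf 1|^2+4N^2\bar c^{\,2}.$$
The identity $|x|^2=2N\bar c^{\,2}+\frac1{2N}\sum_{\{a,b\}}(x_a-x_b)^2$ gives
$$\kappa H(x)=B|x|^2+\kappa\,w^\top y-\sum_{\{a,b\}}K_{ab}\frac{(x_a-x_b)^2}{4}.$$

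Now apply (11) to every ladder. Assign the mass terms of each mirror pair to its tier-2 ladder, and use $s_k^2+t_k^2=2\mu_k^2+2h_k^2$. This yields the exact identity
$$f(X)=\kappa H(x)-\sum_{\text{tier 1}}K_{ab}(E-h_L^2)+\sum_{\text{tier 2}}\Gamma,\tag{12}$$
where
$$\Gamma=2M\mu_0^2+2\sum_{k=1}^L\mu_k^2+2(M+L)h_L^2-2ME-2\sum_{k=1}^L\sum_{l>k}e_l .$$

### 5.4 Every stationary point solves Box-QP

For $x\in P_0$, let $\hat X(x)$ be the extension of $x$ in which all ladders are tight. Its three tiers lie in concentric intervals of lengths $2$, $4$ and $6$, so $\hat X(x)\in P$. The map $\hat X$ is built from maxima, minima and shifts, so it is $1$-Lipschitz in the sup norm. By (12),
$$f(\hat X(x))\ge\kappa H(x).\tag{13}$$

**Lemma 10.** Every $X\in P$ with tier-0 part $x$ satisfies
$$f(X)+2\|X-\hat X(x)\|_B^2\le\kappa H(x)+3M\nu|c|^2+5\kappa\nu r_L^2 .$$

*Proof.* Let $E_1$ and $E_2$ be the total defects of tiers 1 and 2. By (10) and induction along each ladder, $X$ differs from $\hat X(x)$ by at most $2\sqrt{LE_1}$ at each tier-1 node. It differs by at most $2\sqrt{LE_1}+2\sqrt{LE_2}$ at each tier-2 node. Hence
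$$2\|X-\hat X(x)\|_B^2\le16L\nu(ME_1+E_2)=M^2E_1+ME_2.\tag{14}$$

If $c=0$, then $x_{-a}=-x_a$, and by induction mirror nodes have opposite values in $\hat X(x)$. In general, setting $c$ to zero moves $x$ by at most $|c|$ in the sup norm. So in $X$ every tier-2 ladder satisfies
$$|\mu_0|\le|c|+2\sqrt{LE_1}.$$

By (10), $\mu_k^2\le2\mu_0^2+2LE$. Since $M\ge16L^2$,
$$
\begin{aligned}
\Gamma&\le(2M+4L)\mu_0^2-(2M-4L^2)E+2(M+L)r_L^2\\
&\le3M\big(2|c|^2+8LE_1\big)-ME+3Mr_L^2 .
\end{aligned}
$$

There are at most $\nu/2$ ladders, and $12ML\nu\le M^2$. So (12) gives
$$f(X)\le\kappa H(x)+3M\nu|c|^2-(2\kappa-M^2)E_1-ME_2+5\kappa\nu r_L^2 .$$
Add (14) and use $\kappa\ge M^2$. ∎

Let $X$ be $\eta$-stationary with $\eta=r_L^2$, and put $R=N\nu$. For any $x'\in P_0$, the Lipschitz property gives
$$\|\hat X(x')-X\|_B^2\le2\|X-\hat X(x)\|_B^2+2\nu B\|x'-x\|_\infty^2 .$$
Apply (5) with $X'=\hat X(x')$, use (13) and Lemma 10, and divide by $\kappa$. We obtain
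$$H(x')\le H(x)+\frac{3}{64R}|c|^2+4R\|x'-x\|_\infty^2+6Rr_L^2\qquad\text{for all }x'\in P_0.\tag{15}$$

We use (15) with two test points.

**First test point: $c$ is exponentially small.** Let $\theta=1/(8R)$. Keep $y$ fixed and take
$$c'=(1-\theta)(c-\bar c\mathbf 1)+(1+\theta)\bar c\mathbf 1 .$$
The point $x'=(c',y)$ is a translate of a convex combination of $(c,y)$ and $(0,y)$, so it lies in $P_0$.

Since $|c|^2=|c-\bar c\mathbf 1|^2+N\bar c^{\,2}$, we have $H(x')-H(x)\ge\theta|c|^2$ and $\|x'-x\|_\infty\le\theta|c|$. Then (15) gives
$$\Big(\frac1{8R}-\frac1{16R}-\frac3{64R}\Big)|c|^2\le6Rr_L^2 .$$
Hence $|c|\le20Rr_L$.

**Second test point: $y$ is stationary for $q$.** Given $y^*\in[-1,1]^N$, take $c'=0$ and $y'=y+r_L(y^*-y)$. This point $x'$ lies in $P_0$, and $\|x'-x\|_\infty\le22Rr_L$. Moreover,
$$H(x')\ge q(y)+r_L\langle\nabla q(y),y^*-y\rangle-4N^2r_L^2,\qquad H(x)\le q(y)+4N|c|^2 .$$
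Substituting into (15) and dividing by $r_L$ gives
$$\langle\nabla q(y),y^*-y\rangle\le4000R^3r_L .$$

Finally, $R=O(N^3L^2)$ and $r_L=2^{1-L}$. So some $L=O(\log(2+N/\varepsilon))$ makes the right side at most $\varepsilon$. The total mass is then polynomial in the input size. By Lemma 9, we obtain a polynomial-size chores instance in which every CEEI yields a solution of Box-QP. This proves Theorem 2. ∎

## 6. Consequences and open questions

Theorem 1 gives, in polynomial time, an ex-ante EF and ex-ante PO lottery over *indivisible* goods and chores with additive utilities: give item $j$ to agent $i$ with probability $y_{ij}$. By cloning agents, it also gives weighted EF and PO allocations for integer entitlements written in unary.

The algorithm is weakly polynomial, and we have not optimized its exponent. We leave open whether a strongly polynomial algorithm exists, and whether entitlements written in binary can be handled.
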